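\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\ud}{\,{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Point singularities without a force]{One-point singular stationary solutions\\ to the unforced Navier--Stokes system in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nonzero stationary solution of the incompressible Navier--Stokes equations in $\R^3$ which has finite energy and is smooth except at one point. The external force vanishes in the sense of distributions, also at that point. The singularity is $O(|x|^{-1-\delta})$ for every $\delta>0$. Hence the exponents in the known theorems on removable singularities are optimal, and the state of rest is not asymptotically stable in $L^2$ among solutions with a single singular point.

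\medskip
\noindent{\it Mathematics Subject Classification:} 35Q30; 76D05; 35A21; 76D25.

\noindent{\it Keywords:} Navier--Stokes equations; stationary weak solutions; isolated singularities; Slezkin--Landau solutions; head pressure.
\end{abstract}

\maketitle

\section{Introduction}

The velocity $u$ and the pressure $p$ of a viscous incompressible fluid, driven by a force $f$, satisfy the Navier--Stokes system
\begin{equation}\label{NS}
u_t-\Delta u+\dv(u\otimes u)+\nabla p=f,\qquad \dv u=0,\qquad x\in\R^3 .
\end{equation}
Karch, Pilarczyk and Schonbek \cite{KPS} proved that a solution of \eqref{NS} which is small in a scale-invariant space, such as $\dot H^{1/2}$, $L^3$, $L^{3,\infty}$ or the space of fields bounded by $C/|x|$, is asymptotically stable under arbitrarily large $L^2$-perturbations. Their theory covers solutions which are singular at a point for all times. The model examples are the stationary Slezkin--Landau jets \cite{Slezkin,Landau}, see also \cite{CK,KP}. Such a jet is maintained by a force $f=b\delta_0$, and it disappears when $b=0$.

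This leads to a basic question: {\it can a stationary flow have a point singularity when there is no force at all?} It is the simplest case of the regularity problem for stationary solutions which are only locally square integrable, discussed by \v Sver\'ak \cite{Sv}.

The known results exclude such flows under additional assumptions. After the work of Dyer and Edmunds \cite{DE}, Shapiro \cite{Sh}, and Choe and Kim \cite{ChK}, it was shown by Kim and Kozono \cite{KK} that an isolated singularity of a stationary flow is removable if
\begin{equation}\label{removable}
u\in L^3_{loc}\qquad\text{or}\qquad u(x)=o(|x|^{-1})\quad\text{as } x\to0 .
\end{equation}
Miura and Tsai \cite{MT} proved the same when $|u|\le \ve/|x|$ with small $\ve$ and the force vanishes. Solutions which are homogeneous of degree $-1$ and smooth for $x\neq 0$ are Slezkin--Landau jets \cite{TX,Sv}, so they give no example. See \cite{SZ} for a recent rigidity theorem of this type, and \cite{BP} for further examples of singular flows. In the opposite direction, unforced stationary solutions have been built by superposing oscillations of higher and higher frequency: by Luo \cite{Luo} in $L^2$ on tori of dimension at least four, and by Fujii \cite{Fu} in critical Besov spaces. These constructions give rough fields, not isolated singularities.

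The goal of this work is to answer the question affirmatively. We construct a nonzero stationary solution of \eqref{NS} with $f=0$ which is smooth for $x\ne0$, belongs to $L^q(\R^3)$ for all $3/2<q<3$, and is $O(|x|^{-1-\delta})$ at the origin for all $\delta>0$. Thus neither exponent in \eqref{removable} can be improved. To the best of our knowledge, no locally square integrable example with an isolated singularity was known before, whatever its rate.

The solution is a limit of flows driven by two opposite forces, which approach each other and cancel. The picture behind it is due to Schneider \cite{Sch}. He found, by formal matched expansions, that a strong laminar jet issuing from a wall loses its momentum only logarithmically with the distance. Two opposite jets may therefore be felt at distance one even when their sources merge. Our proof uses no expansion and no linearization. It rests on an {\it a priori} estimate, obtained by contradiction from an inviscid limit as in Leray's method \cite{L33}. The main new tool is the pointwise inequality \eqref{head:ineq} for the head pressure. We derive it from an axisymmetric counterpart of a function which Amick \cite{Am} used for plane flows. The limit is then analysed with ideas of Delort \cite{De} and of Lopes Filho, Nussenzveig Lopes and Xin \cite{LNX} on vorticities with a sign.

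\subsection*{Notation.}
\begin{itemize}
\item We write $x=(x_1,x_2,z)$, $x'=(x_1,x_2,0)$, $x^\perp=(-x_2,x_1,0)$, $r=|x'|$, $e_r=x'/r$ and $e_z=(0,0,1)$. {\it The axis} is $\{r=0\}$ and {\it the plane} is $\{z=0\}$.
\item The subscripts $r,z$ denote components of vector fields and partial derivatives of scalar functions.
\item $B_\rho$ is the open ball of radius $\rho$ centred at $0$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\|\cdot\|_q$ is the norm of $L^q(\R^3)$.
\item $L^2_\sigma(\R^3)$ is the space of square integrable divergence free fields, and $R_j$ are the Riesz transforms. Repeated indices are summed.
\item The constants $C$ and $c$ are positive and may differ at each occurrence.
\end{itemize}

\section{Statement of the problem and main results}

\begin{definition}\label{def:weak}
A field $V\in L^2_\sigma(\R^3)$ is an unforced stationary solution if
\begin{equation}\label{SNS}
-\Delta V+\dv(V\otimes V)+\nabla p=0\qquad\text{in }\mathcal D'(\R^3)
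\end{equation}
for some distribution $p$.
\end{definition}

The test functions in \eqref{SNS} need not vanish near the origin. Hence no point force, point source or multipole is allowed there.

\begin{theorem}[Existence of a singular solution]\label{main}
There exists an unforced stationary solution $V$ with $\|V\|_2=1$ which is smooth in $\R^3\setminus\{0\}$ and satisfies
\begin{equation}\label{bounds}
|\nabla^kV(x)|\le C_{k,\delta}\min\big\{|x|^{-1-k-\delta},\,|x|^{-2-k}\big\}
\end{equation}
for all integers $k\ge0$ and all $\delta\in(0,1)$. It is axisymmetric without swirl and symmetric under reflection in the plane.
\end{theorem}

By \eqref{bounds} and the Sobolev embedding, we have
\[
V\in L^q(\R^3)\ \text{ for }\tfrac32<q<3,\quad \nabla V\in L^q(\R^3)\ \text{ for }1<q<\tfrac32,\quad V\in H^s(\R^3)\ \text{ for }s<\tfrac12 .
\]
None of the upper endpoints is attained.

\begin{theorem}[Strength of the singularity]\label{main2}
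The solution constructed in Theorem \ref{main} satisfies
\[
\limsup_{\rho\to0}\frac1\rho\int_{B_\rho}|V|^2\ud x=\infty .
\]
In particular, $V\notin L^{3,\infty}(\R^3)$, $\nabla V\notin L^2(\R^3)$, and $|x||V(x)|$ is unbounded.
\end{theorem}

By the theorem of \cite{KPS}, applied to the zero solution, every $w_0\in L^2_\sigma(\R^3)$ is the initial value of a Leray solution of \eqref{NS} with $f=0$ which tends to zero in $L^2$. The next statement shows that one singular point is enough to destroy this decay.

\begin{corollary}\label{cor:stab}
Let $3/2<q<3$, $0\le s<1/2$ and $\ve>0$. There is a nonzero $w_0\in L^2_\sigma(\R^3)$ with $\|w_0\|_q+\|w_0\|_{H^s}<\ve$ for which \eqref{NS} with $f=0$ has, besides a decaying Leray solution, a distributional solution $w\in C([0,\infty),L^q\cap H^s)$ with $w(0)=w_0$. This solution is smooth for $x\neq0$ and satisfies $\|w(t)\|_2=\|w_0\|_2$ for all $t\geq 0$.
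\end{corollary}

\begin{proof}
Take $w(x,t)=\lambda V(\lambda x)$ with large $\lambda$.
\end{proof}

\begin{rem}
Nonuniqueness for the Cauchy problem is known by other methods \cite{BV,HWY}. The point of Corollary \ref{cor:stab} is that the second solution is stationary and classical away from one point.
\end{rem}

\begin{rem}
We do not determine the exact rate of the singularity. The formal law of \cite{Sch} suggests that the quantity in Theorem \ref{main2} grows like $\log(1/\rho)$. \v Sver\'ak \cite{Sv} conjectured that all stationary solutions in $\R^3\setminus\{0\}$ with $|u|\le C/|x|$ are Slezkin--Landau jets. We do not settle this conjecture. Theorem \ref{main} shows that it becomes false if the bound near the origin is relaxed by any positive power of $|x|$.
\end{rem}

Section \ref{sec:local} contains local estimates. In Section \ref{sec:approx} we construct flows driven by two opposite forces, and in Section \ref{sec:head} we estimate their head pressure. The {\it a priori} estimate is proved in Section \ref{sec:apriori}. Theorems \ref{main} and \ref{main2} are deduced in Section \ref{sec:limit}.

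\section{Estimates for axisymmetric flows}\label{sec:local}

All scalar unknowns below are functions of $(r,z)$. We regard them both as functions of $x\in\R^3$ and as functions of $y=(y',z)\in\R^4\times\R$, where $r=|y'|$. For such functions $\ud y=\pi r^2\ud x$, and the Laplacian of $\R^5$ is
\[
\Delta_5=\partial_r^2+\tfrac3r\partial_r+\partial_z^2=\Delta+\tfrac2r\partial_r .
\]
Let $G(y)=c_0|y|^{-3}$ be the fundamental solution of $-\Delta_5$. Fields $u_re_r+u_ze_z$ are transferred between $\R^3$ and $\R^5$ by keeping their components. The operators $\dv$ and $\curl$ always refer to $\R^3$.

A function $\phi(r,z)$ defines the divergence free field
\begin{equation}\label{U}
u=\cU[\phi]=-r\phi_z\,e_r+(2\phi+r\phi_r)\,e_z .
\end{equation}
It satisfies $\curl u=\eta x^\perp$ with $\eta=-\Delta_5\phi$, and
\[
\curl(-\Delta u+u\cdot\nabla u)=(-\Delta_5\eta+u\cdot\nabla\eta)\,x^\perp .
\]
Thus, for smooth fields \eqref{U}, the unforced stationary system is locally equivalent to
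\begin{equation}\label{eta}
\Delta_5\eta=u\cdot\nabla\eta .
\end{equation}
Under the scaling $u\mapsto\lambda u(\lambda\,\cdot)$, the functions $\phi$ and $\eta$ become $\lambda\phi(\lambda\,\cdot)$ and $\lambda^3\eta(\lambda\,\cdot)$.

Put $A_t=\{1-t<|x|<2+t\}$. In the next lemma it is essential that the exponent in \eqref{axis} can be taken arbitrarily close to $2$.

\begin{lemma}\label{lem:local}
Let $u=\cU[\phi]$ be a smooth solution of \eqref{eta} on $\overline{A_{1/2}}$, and let $m=\int_{A_{1/2}}|u|^2\ud x$. Then, for every $\ve>0$,
\begin{align}
\int_1^2|\eta(0,z)|\ud z&\le C_\ve(1+m)^{2+\ve},\label{axis}\\
\sup_{A_0}|u|&\le Cm^{1/2}(1+m)^2 .\label{sup}
\end{align}
If $m\le1$, then also $\sup_{A_0}|\eta|\le C$.
\end{lemma}

\begin{proof}
We may assume $m>0$. Set
\[
E(t)=m+\int_{A_t}(\eta^2+|\nabla\eta|^2)\ud x+\int_{A_t\cap\{r=0\}}\eta^2\ud z .
\]
Fix $1/4\le t<t'\le1/2$, and write $h=t'-t$, $E'=E(t')$ and $Y=\int_{A_{t+h/2}}\eta^2\ud x$. Multiplying \eqref{eta} by $\eta$ and integrating over $A_s\subset\R^3$, we get
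\[
\int_{A_s}|\nabla\eta|^2\ud x+2\pi\int_{A_s\cap\{r=0\}}\eta^2\ud z
=\int_{\partial A_s}\Big(\eta\,\partial_n\eta+\frac{n_r}{r}\eta^2-\frac12(u\cdot n)\eta^2\Big)\ud S .
\]
Here $|n_r/r|=1/|x|\le2$. By the Chebyshev inequality, there is $s\in(t,t+h/2)$ such that the integrals of $|u|^2$, $\eta^2$ and $\eta^2+|\nabla\eta|^2$ over $\partial A_s$ are at most $8m/h$, $8Y/h$ and $8E'/h$. On spheres we have $\|\eta\|_{L^4}^2\le C\|\eta\|_{L^2}\|\eta\|_{H^1}$. (This way of gaining a dimension is borrowed from \cite{BS}.) Since $Y\le E'$, it follows that
\begin{equation}\label{E1}
E(t)\le m+Ch^{-3/2}(1+m)^{1/2}\,Y^{1/2}E'^{1/2}.
\end{equation}

Next we estimate $Y$. Let $0<\gamma<1$ and $0<b\le1$. The H\"older and Sobolev inequalities on each sphere give
\[
\int_{A_{t'}\cap\{r<2b\}}\eta^2\ud x\le C_\gamma b^{2\gamma}E' .
\]
Let $\zeta$ be the product of two standard cut-off functions. The first equals $1$ on $A_{t+h/2}$ and is supported in $A_{t'}$. The second equals $0$ for $r\le b$ and $1$ for $r\ge2b$. We have $\eta=\curl u\cdot x^\perp/r^2$, and $x^\perp/r^2$ is curl free for $r>0$. Hence
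\[
\int\zeta\eta^2\ud x=\int u\cdot\Big(\nabla(\zeta\eta)\times\frac{x^\perp}{r^2}\Big)\ud x
\le Cm^{1/2}\big(h^{-1}b^{-1}+b^{\gamma-2}\big)E'^{1/2}.
\]
We add the last two estimates and choose $b^{\gamma+2}=(m/E')^{1/2}$. This gives
\[
Y\le Ch^{-1}m^\alpha E'^{1-\alpha},\qquad \alpha=\frac{\gamma}{\gamma+2}.
\]
Inserting this in \eqref{E1} and using the Young inequality, we obtain
\[
E(t)\le\tfrac12E(t')+C(t'-t)^{-4/\alpha}\,m(1+m)^{1/\alpha}.
\]
Iterate along $t_j=\frac12-\frac14\tau^j$, where $0<\tau<1$ and $\tau^{-4/\alpha}<2$. As $E(1/2)$ is finite, we find
\[
E(1/4)\le C_\gamma\, m(1+m)^{1/\alpha}.
\]
Since $1/\alpha\to3$ as $\gamma\to1$, this proves \eqref{axis}.

Finally, $\dv u=0$ and $\curl u=\eta x^\perp$, so $\|u\|_{H^2(A_{1/8})}^2\le CE(1/4)$. Taking $1/\alpha=4$, we get \eqref{sup}, even on $A_{1/8}$. If $m\le1$, then \eqref{eta} is a linear equation in $\R^5$ with a bounded drift, and the local maximum estimate bounds $\eta$.
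\end{proof}

The next lemma expresses the fast decay of odd solutions when the drift is small.

\begin{lemma}\label{lem:barrier}
There is $\ve_0>0$ with the following property. Let $\eta$ be odd in $z$ and solve $\Delta_5\eta=v\cdot\nabla\eta$ for $R<|y|<R'\le\infty$, where $|y||v(y)|\le\ve_0$. Assume that $\eta$ is continuous up to $|y|=R$ and tends to $0$ as $|y|\to R'$. Then
\[
|\eta(y)|\le40\,(R/|y|)^{15/4}\sup_{|y|=R}|\eta| .
\]
\end{lemma}

\begin{proof}
On $\{z\ge0\}$ put $\beta=|y|^{-15/4}g(z/|y|)$, where $g(s)=\frac1{40}+s-\frac{s^2}{10}$. On $[0,1]$ we have $\frac1{40}\le g\le1$ and
\[
|y|^{23/4}\Delta_5\beta=\tfrac{45}{16}g+(1-s^2)g''-4sg'=\tfrac9{128}-\tfrac15-\tfrac{19}{16}s+\tfrac{23}{32}s^2\le-\tfrac18 .
\]
Hence $\Delta_5\beta\le v\cdot\nabla\beta$ if $\ve_0$ is small. Since $\eta=0$ on the plane, the comparison principle gives the claim.
\end{proof}

\begin{corollary}\label{cor:tail}
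There is $\ve_1>0$ with the following property. Let $u=\cU[\phi]$ be a smooth solution of \eqref{eta} for $|x|\ge R/2$. Assume that $\eta$ is odd in $z$ and tends to $0$ at infinity, and that $\|u\|_2^2\le\ve_1R$. Then, for $|x|\ge R$,
\[
|\eta(x)|\le CR^{-3}(R/|x|)^{15/4},\qquad |u(x)|\le CR^{-1}(R/|x|)^{7/4}.
\]
\end{corollary}

\begin{proof}
By scaling, take $R=1$. Lemma \ref{lem:local}, applied at all scales $\ge1$, gives $|x||u|\le C\ve_1^{1/2}\le\ve_0$ and $|\eta|\le C$ for $|x|\ge1$. The first bound now follows from Lemma \ref{lem:barrier}. Let $\zeta$ be smooth, equal to $0$ on $B_1$ and to $1$ outside $B_2$. The curl and the divergence of $\zeta u\in L^2$ are bounded by $C\langle x\rangle^{-11/4}$. The field $\zeta u$ is recovered from them by convolution with kernels of size $C|x|^{-2}$, which gives the second bound.
\end{proof}

\section{Existence of approximate solutions}\label{sec:approx}

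For $0<a\le1/4$, let $K^\pm$ be the closed balls of radius $a$ centred at $\pm e_z$, in $\R^3$ or in $\R^5$.

\begin{definition}\label{def:jet}
A two-jet flow of radius $a$ is a field $u=\cU[\phi]$ with $\phi=G*\eta$, where $\eta(r,z)$ is Lipschitz, odd in $z$ and $O(|x|^{-15/4})$ at infinity, and
\begin{itemize}
\item[{\it i)}] $\eta=\pm\lambda$ on $K^\pm$ for some constant $\lambda>0$;
\item[{\it ii)}] equation \eqref{eta} holds outside $K^+\cup K^-$.
\end{itemize}
\end{definition}

Such a flow satisfies $|u|\le C\langle x\rangle^{-7/4}$, so it has finite energy. By elliptic regularity, $\eta$ and $u$ are smooth outside the balls, and $\eta$ is $C^1$ up to their boundary. By the maximum principle,
\begin{equation}\label{sign}
0<\eta<\lambda\quad\text{in }\{z>0\}\setminus K^+,\qquad \phi>0\quad\text{in }\{z>0\}.
\end{equation}

\begin{lemma}\label{lem:exist}
For each $a\in(0,1/4]$ there are two-jet flows of radius $a$ with arbitrarily large $\|u\|_2$.
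\end{lemma}

\begin{proof}
Let $\mathcal X$ be the Banach space of continuous vector fields on $\R^5$ which are equivariant under $O(4)\times O(1)$ and have finite norm $\|v\|_{\mathcal X}=\sup\langle y\rangle^{3/2}|v(y)|$. Fix $N>0$. For $\|v\|_{\mathcal X}\le N$, consider the linear problem
\[
\Delta_5\eta=v\cdot\nabla\eta\ \text{ outside }K^+\cup K^-,\qquad \eta=\pm1\ \text{ on }K^\pm,\qquad \eta\to0\ \text{ at infinity}.
\]
We solve it first in large balls, with zero data on the outer sphere \cite[Thm.~9.15]{GT}. By uniqueness, these solutions depend only on $(r,z)$ and are odd in $z$. The maximum principle, Lemma \ref{lem:barrier} and the local $W^{2,q}$-estimates allow us to pass to the limit. We obtain a solution $\eta_v$, unique by the maximum principle, with
\[
|\eta_v|\le C(N)\langle y\rangle^{-15/4},\qquad |\nabla\eta_v|\le C(a,N).
\]

The fields $u_v=\cU[G*\eta_v]$ are bounded by $C(N)\langle y\rangle^{-7/4}$ and are locally equicontinuous. Hence they form a precompact subset of $\mathcal X$. By the uniform bounds and uniqueness, the map $v\mapsto u_v$ is continuous. Since $\curl u_v=x^\perp$ in $K^+$, we have
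\begin{equation}\label{lower}
\|u_v\|_2\ge c(a),\qquad \|u_v\|_{\mathcal X}\ge c(a).
\end{equation}
By the Schauder theorem, the map $v\mapsto Nu_v/\|u_v\|_{\mathcal X}$ has a fixed point. It is a two-jet flow $u$ with $\|u\|_{\mathcal X}=N$.

Suppose that $\|u\|_2$ stays bounded along a sequence $N\to\infty$. Then $\lambda$ is bounded, by \eqref{lower}. The bound $|\eta|\le\lambda$ and Corollary \ref{cor:tail} give $|\eta|\le C\langle y\rangle^{-15/4}$ uniformly in $N$. So $\|u\|_{\mathcal X}$ is bounded, which is a contradiction.
\end{proof}

Let us identify the force which drives a two-jet flow. On $\partial K^+$, the exterior limit of $|\nabla\eta|$ is a continuous function $g(z)\ge0$. The jump of the normal derivative of $\eta$ gives
\[
\curl(-\Delta u+u\cdot\nabla u)=g(|z|)\,x^\perp\big(\ud S|_{\partial K^+}-\ud S|_{\partial K^-}\big)=\curl f,
\]
where $f=a\,g(|z|)(\mathbf 1_{K^+}-\mathbf 1_{K^-})e_z$. Define
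\[
F(x)=\int_z^\infty f(x_1,x_2,s)\cdot e_z\ud s,\qquad T=u\otimes u+F\,e_z\otimes e_z .
\]
The function $F$ is bounded, nonnegative and even in $z$. It is supported in $\{r\le a,\ |z|\le1+a\}$ and is independent of $z$ for $|z|\le1/2$. So the force acts as an additional nonnegative stress near the axis, and
\begin{equation}\label{eqT}
-\Delta u+\dv T+\nabla p=0\quad\text{in }\mathcal D'(\R^3),\qquad p=R_iR_jT_{ij}.
\end{equation}
Indeed, the left-hand side belongs to $H^{-2}(\R^3)$ and has zero curl and zero divergence.

Outside the balls we have $f=0$, so $p$ is smooth there. It tends to $0$ at infinity, because $p\in L^2$ and $\nabla p$ is bounded for $|x|\geq 2$. For $\zeta\in C_c^\infty(B_{2L})$, the usual pointwise bound on $R_iR_j\zeta$ gives
\begin{equation}\label{press}
\Big|\int p\,\zeta\ud x\Big|\le C\big(\|\zeta\|_\infty+L\|\nabla\zeta\|_\infty\big)\int\Big(1+\frac{|x|}L\Big)^{-3}\tr T\ud x .
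\end{equation}

\section{Head pressure inequalities}\label{sec:head}

Let $u$ be a two-jet flow. We denote by $\Phi=p+\frac12|u|^2$ its head pressure, which is even in $z$, and we put
\[
\sigma=z+\tfrac12r^2\phi .
\]
Here $r^2\phi$ is the Stokes stream function, and $\sigma$ scales as a length. Outside the balls we have $\nabla\Phi=u\times\curl u-\curl\curl u$, that is,
\begin{equation}\label{gradPhi}
\Phi_r=-2\eta\sigma_r+r\eta_z,\qquad \Phi_z=-2\eta\sigma_z-r\eta_r .
\end{equation}

The following theorem bounds the head pressure at a point by its value on the axis at height $\sigma$. Where the stream function is large, this height lies far downstream.

\begin{theorem}[Head pressure inequality]\label{th:head}
We have $\Phi\le0$ on the plane. Moreover, if $x\in\{z>0\}\setminus K^+$ and $\sigma(x)>1+a$, then
\begin{equation}\label{head:ineq}
\Phi(x)\le\Phi\big(0,\sigma(x)\big)=2\int_{\sigma(x)}^\infty\eta(0,s)\ud s .
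\end{equation}
\end{theorem}

\begin{proof}
On the plane, \eqref{sign} and \eqref{gradPhi} give $\Phi_r=r\eta_z\ge0$. On the axis, $\Phi_z=-2\eta$. Since $\Phi\to0$ at infinity, this proves the first claim and the equality in \eqref{head:ineq}.

Extend $\eta$ evenly in $r$ to the half-plane $\{(r,z):r\in\R,\ z>0\}$, in which $K^+$ is a disc. By unique continuation, $\eta$ is not constant on any open set outside the disc. By the strong maximum principle in $\R^5$, it therefore has no local extremum there. Also, by Sard's theorem, the points $x$ for which $\mu=\eta(x)\in(0,\lambda)$ is a regular value are dense outside the disc. By continuity, it suffices to consider such points.

The component $\mathcal C$ of $\{\eta=\mu\}$ through $x$ is a smooth Jordan curve. It encloses the disc, since otherwise it would enclose an extremum. By the absence of extrema, $\eta>\mu$ inside $\mathcal C$ and $\eta<\mu$ outside. Hence $\mathcal C$ is the whole level set, and it is symmetric about the axis. A symmetric Jordan curve meets the axis in exactly two points. Let $(0,\ell)$ be the upper one. Then $\ell>1+a$ and
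\begin{equation}\label{mono}
\eta(0,s)>\mu\ \text{ for }1+a<s<\ell,\qquad \eta(0,s)<\mu\ \text{ for }s>\ell .
\end{equation}

Now let $\Gamma=\Phi+2\eta\sigma$. By \eqref{gradPhi},
\[
{\rm d}\Gamma=2\sigma\ud\eta+r\,(\eta_z\ud r-\eta_r\ud z).
\]
Follow the arc $\mathcal C\cap\{r\ge0\}$ starting from $(0,\ell)$. Since $\nabla\eta$ points inwards, the unit tangent is $(-\eta_z,\eta_r)/|\nabla\eta|$. So the derivative of $\Gamma$ along the arc is $-r|\nabla\eta|\le0$, and $\Gamma(x)\le\Gamma(0,\ell)$. Writing $\sigma=\sigma(x)$, we obtain
\[
\Phi(x)\le\Phi(0,\ell)+2\mu(\ell-\sigma)=\Phi(0,\sigma)+2\int_\sigma^\ell\big(\mu-\eta(0,s)\big)\ud s .
\]
By \eqref{mono}, the last integral is nonpositive both for $\sigma\le\ell$ and for $\sigma\ge\ell$.
\end{proof}

The sign of $\Phi$ on the plane controls the velocity there.

\begin{corollary}\label{cor:plane}
Let $\chi\in C_c^\infty(\R^3)$ be independent of $z$ near the plane, and let $\zeta=\chi^2$. Then
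\begin{equation}\label{plane}
\begin{split}
\frac14\int_{z=0}\zeta|u|^2\ud x'\le{}&\int_{z=0}\big(4|\nabla\chi|^2+\zeta F\big)\ud x'\\
&+\int_{z>0}\big(p\,\zeta_z+Te_z\cdot\nabla\zeta+u_z\Delta\zeta\big)\ud x .
\end{split}
\end{equation}
\end{corollary}

\begin{proof}
Multiply the vertical component of \eqref{eqT} by $\zeta$ and integrate over $\{z>0\}$. Using $\dv u=0$, and $u_z=0$ on the plane, we get
\[
\int_{z=0}\big(-\zeta p+u\cdot\nabla\zeta-\zeta F\big)\ud x'=\int_{z>0}\big(p\,\zeta_z+Te_z\cdot\nabla\zeta+u_z\Delta\zeta\big)\ud x .
\]
On the plane, $-p\ge\frac12|u|^2$ and $|u\cdot\nabla\zeta|\le\frac14\zeta|u|^2+4|\nabla\chi|^2$.
\end{proof}

Note that $\zeta_z\mathbf 1_{\{z>0\}}$ is smooth, so the pressure term in \eqref{plane} can be estimated by \eqref{press}.

\section{An a priori estimate}\label{sec:apriori}

For a two-jet flow we put $\cE=\int_{\R^3}\tr T\ud x\ge\|u\|_2^2$. This quantity scales as a length. The next theorem says that the energy cannot concentrate at distances much smaller than $\cE$, however strong the forces are.

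\begin{theorem}\label{th:apriori}
For every $\delta\in(0,1)$ there are $a_\delta>0$ and $C_\delta>0$ such that all two-jet flows of radius $a\le a_\delta$ satisfy
\[
\int_{B_\rho}\tr T\ud x\le C_\delta\,\cE^\delta\rho^{1-\delta}\qquad\text{for all }\rho\ge1 .
\]
\end{theorem}

We need a lemma on weak limits of superharmonic functions. It is a higher-dimensional variant of Delort's argument \cite{De}: at most half of the lost energy can point in any one direction.

\begin{lemma}\label{lem:defect}
Let $O\subset\R^5$ be open and let $w_n\rightharpoonup w$ in $H^1_{loc}(O)$. Assume that $-\Delta_5w_n=\mu_n+g_n$, where $\mu_n$ are nonnegative measures and $\{g_n\}$ is precompact in $H^{-1}_{loc}(O)$. If
\[
\nabla(w_n-w)\otimes\nabla(w_n-w)\ud y\rightharpoonup\Lambda
\]
as measures on $O$, then $e\cdot\Lambda e\le\frac12\tr\Lambda$ for every unit vector $e$.
\end{lemma}

\begin{proof}
Put $Q(v)=\int_{\R^5}\big(|\nabla v|^2-2(\partial_ev)^2\big)\ud y$. Since $-\Delta_5(\frac{c_0}2|y|^{-1})=G$, for $\mu\in C_c^\infty(\R^5)$ we have
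\begin{equation}\label{kernel}
Q(G*\mu)=\iint k(y-\tilde y)\ud\mu(y)\ud\mu(\tilde y),\qquad
k=G+c_0\,\partial_e^2\frac1{|y|}=3c_0\frac{(e\cdot y)^2}{|y|^5}.
\end{equation}
This formula extends to compactly supported measures $\mu\ge0$ with $\nabla G*\mu\in L^2$. Indeed, for them $\iint G(y-\tilde y)\ud\mu\ud\mu<\infty$, so the diagonal is a null set. Radial mollifications of $k$ are bounded by $3G$, because $0\le k\le3G$ and $G$ is superharmonic. Thus dominated convergence applies. We set $k(0)=0$, which makes $k$ nonnegative and lower semicontinuous.

Along a subsequence, $g_n$ converges in $H^{-1}_{loc}$. Then $\mu_n$ converges to some $\mu\geq0$, weakly in $H^{-1}_{loc}$ and as measures. Fix $0\le\zeta\in C_c^\infty(O)$, and put $v_n=G*(\zeta\mu_n)$ and $v=G*(\zeta\mu)$. The distributions
\[
-\Delta_5(\zeta w_n-v_n)=\zeta g_n-2\nabla\zeta\cdot\nabla w_n-w_n\Delta_5\zeta
\]
converge strongly in $\dot H^{-1}(\R^5)$. Hence $\zeta\nabla(w_n-w)-\nabla(v_n-v)\to0$ in $L^2$. Since $\nabla v_n\rightharpoonup\nabla v$ in $L^2$, we get
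\[
\int\zeta^2\ud(\tr\Lambda-2e\cdot\Lambda e)=\lim Q(v_n-v)=\lim Q(v_n)-Q(v).
\]
The right-hand side is nonnegative, by \eqref{kernel} and lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:apriori}]
{\it Step 1. An inviscid limit.}
Suppose that the theorem fails for some $\delta$. Then there are two-jet flows $u_n$ of radii $a_n\to0$ with
\[
\sup_{\rho\ge1}\rho^{\delta-1}\int_{B_\rho}\tr T_n\ud x\ge n\,\cE_n^\delta .
\]
The supremum is attained at some $\rho_n\ge1$. Put $M_n=\rho_n^{-1}\int_{B_{\rho_n}}\tr T_n\ud x$. The supremum equals $(\rho_nM_n)^\delta M_n^{1-\delta}\le\cE_n^\delta M_n^{1-\delta}$, so $M_n\to\infty$.

We replace $u_n$ by $\rho_nu_n(\rho_n\,\cdot)$, rescale all related quantities accordingly, and keep the notation. The balls are now centred at $\pm d_ne_z$, where $d_n=1/\rho_n\le1$, and
\begin{equation}\label{growth}
\int_{B_1}\tr T_n\ud x=M_n,\qquad \int_{B_\rho}\tr T_n\ud x\le M_n\rho^{1-\delta}\quad\text{for }\rho\ge d_n .
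\end{equation}
Along a subsequence, $d_n\to d\in[0,1]$ and
\[
U_n=M_n^{-1/2}u_n\rightharpoonup U\ \text{ in }L^2_{loc},\qquad M_n^{-1}T_n\rightharpoonup\overline T=U\otimes U+D\ \text{ as measures}.
\]
Here $D$ is the limit of $(U_n-U)\otimes(U_n-U)+M_n^{-1}F_n\,e_z\otimes e_z$, so it is a nonnegative matrix-valued measure. Put $\nu=\tr D$. By \eqref{growth},
\begin{equation}\label{growth2}
\tr\overline T\big(\overline{B_1}\big)\ge1,\qquad \tr\overline T(B_\rho)\le\rho^{1-\delta}\quad\text{for }\rho>d .
\end{equation}
In particular, $\langle x\rangle^{-1}$ is integrable with respect to $\tr\overline T$. For a test function $\zeta$, the functions $R_iR_j\zeta$ are continuous and $O(|x|^{-3})$. So, by \eqref{growth}, $M_n^{-1}p_n$ converges to a distribution $P$. Dividing \eqref{eqT} and \eqref{press} by $M_n$, we obtain
\begin{gather}
\dv\overline T+\nabla P=0,\label{Euler}\\
|\langle P,\zeta\rangle|\le CL^{1-\delta}\big(\|\zeta\|_\infty+L\|\nabla\zeta\|_\infty\big)\quad\text{for }\zeta\in C_c^\infty(B_{2L}),\ L\ge1 .\label{P}
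\end{gather}
We shall prove that $\overline T=0$, which contradicts \eqref{growth2}.

\medskip
{\it Step 2. Structure of the defect.}
We claim that
\begin{equation}\label{D}
D_{11}+D_{22}\le D_{33}\ \text{ in }\R^3,\qquad D=\tfrac12(e_r\otimes e_r+e_z\otimes e_z)\,\nu\ \text{ in }\{r>0\}.
\end{equation}
If $d=0$, then $D$ has no mass at the origin, by \eqref{growth2}. So it suffices to work in the set $O$, which is the whole space if $d>0$ and the complement of the origin if $d=0$.

Let $\varphi_n=M_n^{-1/2}\phi_n$. By \eqref{U}, $\varphi_n=r^{-2}\int_0^r s\,(U_n)_z\ud s$. The Hardy inequality in the variable $r^2$ shows that $\varphi_n$ is bounded in $L^2_{loc}(\R^3)$. Then \eqref{U} shows that $\varphi_n$ is bounded in $H^1_{loc}(\R^5)$. We may assume that $\varphi_n\to\varphi$ weakly in $H^1_{loc}(\R^5)$ and strongly in $L^2_{loc}(\R^5)$. Clearly $U=\cU[\varphi]$.

We apply Corollary \ref{cor:plane} with $\chi$ supported in $O$. If $d=0$, the term containing $F_n$ vanishes for large $n$. If $d>0$, we use that $F_n$ is independent of $z$ for $|z|\le d_n/2$, which gives $\int_{z=0}F_n\ud x'\le M_n/d_n$. By \eqref{press} and \eqref{growth}, the other terms are $O(M_n)$. On the plane we have $\pi|U_n|^2\ud x'=|\partial_z\varphi_n|^2\ud y'$. Hence $\partial_z\varphi_n$ is bounded in $L^2_{loc}(O\cap\{z=0\})$. (A trace bound plays a similar role in \cite{LNX}.)

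The functions $w_n=\varphi_n\mathbf 1_{\{z>0\}}$ satisfy
\[
-\Delta_5w_n=M_n^{-1/2}\eta_n\mathbf 1_{\{z>0\}}-\partial_z\varphi_n\,\delta_{\{z=0\}} .
\]
The first term is nonnegative. The second is precompact in $H^{-1}_{loc}(O)$, because the trace operator from $H^1$ to $L^2_{loc}$ is compact. So Lemma \ref{lem:defect} applies to a subsequence of $w_n$, and also to the mirror images of these functions. Adding the two conclusions, we see that the limit $\Lambda$ of $\nabla(\varphi_n-\varphi)\otimes\nabla(\varphi_n-\varphi)\ud y$ satisfies
\begin{equation}\label{half}
e\cdot\Lambda e\le\tfrac12\tr\Lambda\quad\text{in }O,\qquad |e|=1 .
\end{equation}

Let $w=w(r,z)\in H^1_{loc}(\R^5)$, let $W=\cU[w]$, and let $\zeta$ be an axisymmetric test function. Since $rW_z^2=r^3w_r^2+2(r^2w^2)_r$, we have
\[
\pi\int\zeta W_r^2\ud x=\int\zeta w_z^2\ud y,\qquad
\pi\int\zeta W_z^2\ud x=\int\Big(\zeta w_r^2-2\frac{\zeta_r}r\,w^2\Big)\ud y .
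\]
For $w=\varphi_n-\varphi$, the last term tends to zero because $\zeta_r/r$ is bounded. So \eqref{half} with $e=e_z$, together with $F_n\ge0$, gives the first part of \eqref{D}.

Off the axis, the density of $\Lambda$ with respect to $\tr\Lambda$ is a symmetric matrix of trace $1$, with range in the span of $e_r$ and $e_z$. By \eqref{half}, its eigenvalues are at most $1/2$. Hence it equals $\frac12(e_r\otimes e_r+e_z\otimes e_z)$. On compact sets off the axis, $F_n=0$ for large $n$ because $a_n\to0$, and $\varphi_n\to\varphi$ in $L^2$. The second part of \eqref{D} now follows from \eqref{U}.

\medskip
{\it Step 3. The limiting head pressure.}
In $\{r>0\}$, the functions $M_n^{-1}\Phi_n$ converge to the distribution $\overline\Phi=P+\frac12\tr\overline T$. We claim that
\begin{equation}\label{neg}
\text{if } U\ne0,\quad\text{then }\ \overline\Phi\le0\ \text{ in }\{r>0\}.
\end{equation}

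Assume $U\ne0$, and let $Z$ be a compact subset of $\{r>0,\ z>0\}$. In the upper half of $\R^5$, the functions $\varphi_n$ are positive and superharmonic, and their limit is not zero. By the weak Harnack inequality, $\varphi_n\ge c>0$ on $Z$ for large $n$. Hence $\sigma_n\ge cM_n^{1/2}$ on $Z$.

For $s\ge4$, we apply \eqref{axis} to $su_n(s\,\cdot)$, with $\ve=\delta/2$. By \eqref{growth}, we have $m\le3M_ns^{-\delta}$, so
\[
\int_s^{2s}\eta_n(0,z)\ud z\le Cs^{-2}\big(1+M_ns^{-\delta}\big)^{2+\delta/2}.
\]
We sum over $s=2^jcM_n^{1/2}$, $j\geq0$, and use Theorem \ref{th:head}. This gives
\[
\sup_Z\Phi_n\le CM_n^{-1+(1-\delta/2)(2+\delta/2)}\le CM_n^{1-\delta/2}.
\]
By this bound and by symmetry, $\overline\Phi\le0$ in $\{r>0,\ z\ne0\}$.

It remains to cross the plane. By \eqref{D}, the vertical component of \eqref{Euler} reads
\begin{equation}\label{vertical}
\langle\overline\Phi,\xi_z\rangle=-\int\Big(\tfrac12(U_z^2-U_r^2)\,\xi_z+U_rU_z\,\xi_r\Big)\ud x,\qquad \xi\in C_c^\infty(\{r>0\}).
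\end{equation}
Fix an even function $\vartheta\in C_c^\infty((-2,2))$ which equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$. Let $0\le\zeta\in C_c^\infty(\{r>0\})$ and $0<\tau<1/2$. Put $\zeta^\tau=\zeta\,\vartheta(z/\tau)$ and $I^\tau=\int_{-\infty}^z\zeta^\tau\ud s$. Then
\[
\langle\overline\Phi,\zeta\rangle\le\langle\overline\Phi,\zeta^\tau\rangle
=\big\langle\overline\Phi,\partial_z(\vartheta(z)I^\tau)\big\rangle-\big\langle\overline\Phi,\vartheta'(z)I^\tau\big\rangle .
\]
As $\tau\to0$, the gradient of $\vartheta(z)I^\tau$ stays bounded and tends to zero almost everywhere. So the first term on the right tends to zero, by \eqref{vertical}. The second one does too, since $\vartheta'(z)I^\tau\to0$ in $C_c^\infty(\{r>0\})$. This proves \eqref{neg}.

\medskip
{\it Step 4. The weak limit $U$ vanishes.}
We combine \eqref{neg} with the balance of radial momentum, in the spirit of the Liouville theorem in \cite{KPR}. Let $H\in C_c^\infty(\{r>0\})$ be axisymmetric and nonnegative. Testing \eqref{Euler} with $Hx'$ and using \eqref{D}, we find
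\begin{equation}\label{virial}
\langle\overline\Phi,2H+rH_r\rangle=\int q[H]\ud x+\frac12\int H\ud\nu\ge\int q[H]\ud x,
\end{equation}
where
\[
q[H]=HU_z^2+\tfrac12rH_r(U_z^2-U_r^2)-rH_zU_rU_z .
\]

Suppose $U\ne0$. For $0<\kappa<1<L$, take
\[
H=h^\kappa\,\vartheta(|x|/L),\qquad h^\kappa=h\,\big(1-\vartheta(rh/\kappa)\big),\qquad h=\langle x\rangle^{-1}.
\]
Since $rh$ increases with $r$, we have $2h^\kappa+r\partial_rh^\kappa\ge0$. By \eqref{neg}, \eqref{growth2} and \eqref{P}, the left-hand side of \eqref{virial} is therefore at most
\[
\big\langle\overline\Phi,\,h^\kappa\,r\partial_r\big(\vartheta(|x|/L)\big)\big\rangle\le C(\kappa)L^{-\delta}.
\]
Moreover, $H+r|\nabla H|\le Ch$ uniformly in $\kappa$ and $L$, and $h|U|^2$ is integrable. Letting $L\to\infty$ and then $\kappa\to0$, we get $\int q[h]\ud x\le0$. However,
\[
q[h]=hU_z^2+\tfrac12h^3\big((x\cdot U)^2-|x|^2U_z^2\big)\ge\tfrac12hU_z^2+\tfrac12h^3(x\cdot U)^2 .
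\]
This forces $U_z=U_r=0$, contrary to our supposition. Hence $U=0$.

\medskip
{\it Step 5. The defect vanishes.}
Now $\overline T=D$. Let $\xi=z/\langle x\rangle$ and $X=\cU[\xi]$. We test \eqref{Euler} with the divergence free fields $\cU[\xi\,\vartheta(|x|/L)]$. Their gradients are bounded by $C\langle x\rangle^{-1}$, uniformly in $L\ge1$. Letting $L\to\infty$, we obtain
\[
\int\nabla X:\ud D=0 .
\]
Off the axis, \eqref{D} gives
\[
\nabla X:D=\tfrac12(\partial_rX_r+\partial_zX_z)\,\nu=-\frac{X_r}{2r}\,\nu=\tfrac12\xi_z\,\nu .
\]
On the axis, $\nabla X=\xi_z\,{\rm diag}(-1,-1,2)$, and \eqref{D} gives
\[
\nabla X:D=\xi_z\,(2D_{33}-D_{11}-D_{22})\ge\tfrac12\xi_z\,\nu .
\]
Since $\xi_z=(1+r^2)\langle x\rangle^{-3}>0$, we conclude that $\nu=0$. Thus $\overline T=0$, which is the desired contradiction.
\end{proof}

\section{Construction of the singular solution}\label{sec:limit}

We use the standard interior estimate for unforced stationary solutions. If $|u|\le N$ in a ball of radius $R\le1/N$, then $u$ is smooth there, and $|\nabla^ku|\le C_kNR^{-k}$ at the centre.

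\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem:exist}, there are two-jet flows $u_n$ with $a_n\to0$ and $\cE_n\to\infty$. Put $V_n(x)=\cE_nu_n(\cE_nx)$, and let $T_n=V_n\otimes V_n+F_n\,e_z\otimes e_z$ be the rescaled stress. Then $F_n$ is supported in $B_{2/\cE_n}$. By Theorem \ref{th:apriori}, for each $\delta\in(0,1)$ and all large $n$,
\begin{equation}\label{final}
\int_{\R^3}\tr T_n\ud x=1,\qquad \int_{B_\rho}\tr T_n\ud x\le C_\delta\rho^{1-\delta}\quad\text{for }\rho\ge1/\cE_n .
\end{equation}
In particular, $\|F_n\|_1\to0$, and so $\|V_n\|_2\to1$.

By \eqref{sup} and the interior estimate, a subsequence of $V_n$ converges in $C^\infty_{loc}(\R^3\setminus\{0\})$ to a field $V$. Corollary \ref{cor:tail} gives
\begin{equation}\label{tail}
|V_n(x)|\le C|x|^{-7/4},\qquad|\eta_n(x)|\le C|x|^{-15/4}\qquad\text{for }|x|\ge1/\ve_1 .
\end{equation}
By \eqref{final}, no energy is lost at the origin. By \eqref{tail}, none is lost at infinity. Hence $V_n\to V$ strongly in $L^2(\R^3)$, $\|V\|_2=1$, and $T_n\to V\otimes V$ in $L^1(\R^3)$. Passing to the limit in \eqref{eqT}, we obtain \eqref{SNS} with $p=R_iR_j(V_iV_j)$. The symmetries are preserved in the limit.

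We have $\rho^{-1}\int_{B_\rho}|V|^2\ud x\le C_\delta\rho^{-\delta}$ for all $\rho>0$. So \eqref{sup} gives $|V(x)|\le C_\delta|x|^{-1-5\delta/2}$ for $|x|\le1$. Next, by \eqref{SNS}, $V$ is the convolution of $V\otimes V$ with the gradient of the Stokes fundamental solution. This kernel is bounded by $C|x|^{-2}$, while $|V|^2$ is integrable and $O(|x|^{-7/2})$ at infinity. Hence $|V(x)|\le C|x|^{-2}$ for $|x|\ge1$.

As $\delta$ is arbitrary, this proves \eqref{bounds} for $k=0$. For $k\ge1$, apply the interior estimate in the ball centred at $x$ of radius $c\min\{|x|^{1+\delta},|x|\}$, and rename $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
An odd potential is recovered from its field \eqref{U} by
\begin{equation}\label{recover}
\phi=\frac1{r^2}\int_0^rs\,u_z(s,z)\ud s\quad(z\ne0),\qquad \phi=-\frac1r\int_0^zu_r(r,s)\ud s\quad(r\ne0).
\end{equation}
Therefore $V=\cU[\phi]$, where $\phi$ is odd in $z$, smooth off the origin, and nonnegative and superharmonic in the upper half of $\R^5$.

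Suppose that the theorem is false. Since $V\in L^2$, we then have
\begin{equation}\label{Morrey}
\int_{B_\rho}|V|^2\ud x\le C\rho\qquad\text{for all }\rho>0 .
\end{equation}
Passing to the limit in \eqref{plane}, we see that this inequality holds for $V$, with $F=0$, whenever $\chi$ vanishes near the origin. Fix $\chi_0\in C_c^\infty(B_2)$ which equals $1$ on $B_1$ and is independent of $z$ near the plane. Take $\chi=\chi_0(\cdot/L)-\chi_0(\cdot/\rho)$ with $2\rho<L$. Each term on the right of \eqref{plane} is the sum of a contribution at scale $\rho$ and one at scale $L$. By \eqref{Morrey} and \eqref{press}, both are bounded independently of $\rho$ and $L$. Hence
\begin{equation}\label{finite}
\int_{z=0}|V|^2\ud x'<\infty .
\end{equation}

Let $\rho_j\to0$. By \eqref{Morrey} and \eqref{sup}, a subsequence of $\rho_jV(\rho_j\,\cdot)$ converges in $C^\infty_{loc}(\R^3\setminus\{0\})$. By \eqref{recover}, the limit is $\cU[\tilde\phi]$, where $\tilde\phi$ is odd, and nonnegative and superharmonic for $z>0$. The integral in \eqref{finite} is scale invariant, so the limit field vanishes on the punctured plane. Thus $\tilde\phi=\tilde\phi_z=0$ there, and the Hopf lemma gives $\tilde\phi=0$.

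Since the sequence $\rho_j$ was arbitrary, $V(x)=o(|x|^{-1})$ as $x\to0$. By the theorem of Kim and Kozono quoted in \eqref{removable}, $V$ is smooth in $\R^3$. Then $\eta$ solves \eqref{eta} in all of $\R^5$, and it tends to $0$ at infinity by \eqref{tail}. The maximum principle gives $\eta=0$. So $V\in L^2$ is curl free and divergence free, and therefore zero. This contradicts $\|V\|_2=1$.

Each of the three properties excluded in the last sentence of the theorem would imply \eqref{Morrey}. This completes the proof.
\end{proof}

\end{document}
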